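\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Eh}{\hat{\mathcal{E}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\ey}{\tfrac12}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title[Scattering in the spatial three-body problem]{Hyperbolic Scattering Solutions of the Spatial Newtonian Three-body Problem and Their Morse Indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Newtonian three-body problem in $\rr^d$, $d\ge3$, with two arbitrary masses and a sufficiently small positive third mass. We prove that any two collision-free asymptotic velocities of equal energy are joined by a bi-hyperbolic solution, once binary collisions are regularized. For every incoming velocity, the outgoing velocities of collision-free solutions contain an open set of full measure. For these masses this answers Montgomery's question whether a scattered beam has a dense image. The solutions are saddle points of the action, and we determine their Morse indices.
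\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let three point masses $m_1,m_2,m_3>0$ move in $\rr^d$, $d\ge3$, according to
\begin{equation}\label{eq:newton}
m_i\ddot q_i=\frac{\partial U}{\partial q_i}(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.
\end{equation}
We work in $\X=\{q:\sum m_iq_i=0\}$. By $\Eh$ we denote the set of collision-free $q\in\X$ with $\sum m_i|q_i|^2=1$, an open dense subset of a sphere of dimension $2d-1$.

\begin{defi}
Let $a,b\in\Eh$. A solution of energy $h>0$, defined on $\rr$, \textbf{scatters $a$ to $b$} if
$$\lim_{t\to-\infty}\dot q(t)=\sqrt{2h}\,a,\qquad \lim_{t\to+\infty}\dot q(t)=\sqrt{2h}\,b.$$
We use the same words for a \textbf{regularized solution}, which may have finitely many binary collisions and is continued through them in the classical way.
\end{defi}

Such a solution is hyperbolic at both ends, and its normalized configuration runs from $-a$ to $b$. For two bodies, almost every pair $(a,b)$ is realized by a Kepler hyperbola. Hu, Ou and Yu \cite{HOY} asked which pairs occur for more bodies, and built a Morse index theory with a view to finding these solutions as non-minimizing critical points. Maderna and Venturelli \cite{MV20,MV26} ask whether the pairs that occur are dense. The last of the four problems in Montgomery's book \cite{Mont} asks whether a beam, that is, the family of solutions with a given $a$, has a dense set of outcomes $b$.

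If only one end is prescribed, solutions can be found by minimization \cite{MV20,PT}. Much less is known with two ends. Duignan, Moeckel, Montgomery and Yu \cite{DMMY} proved that for generic $a$ the set of outcomes has non-empty interior. Moeckel \cite{Mk} treated the isosceles subproblem, and Lie and Yu \cite{LY} solved the planar problem with a strong force in place of Newton's. There are also results for the spatial $n$-centre problem \cite{Kn,BDT,BBD} and for restricted problems \cite{CY}. To our knowledge, density in the spatial Newtonian problem was not known for any choice of three positive masses.

\begin{thm}\label{thm:scatter}
Given $d\ge3$ and $m_1,m_2>0$, there is $\bar m>0$ such that the following holds for all $0<m_3<\bar m$ and $h>0$.
\begin{enumerate}
\item[(a).] For all $a,b\in\Eh$, some regularized solution of energy $h$ scatters $a$ to $b$.
\item[(b).] For every $a\in\Eh$, the set of $b$ to which $a$ is scattered by a collision-free solution of energy $h$ contains an open subset of $\Eh$ of full measure.
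\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is contained in Proposition \ref{prop:solution}. Part (b) is proved at the end of Section \ref{sec:index}.
\end{proof}

\begin{rem}
The threshold $\bar m$ does not depend on $a$ and $b$. The light body may enter or leave with any share of the total energy, so the theorem is not a perturbation of the restricted problem. On the other hand, $\bar m$ comes from a compactness argument and is not explicit. We make no claim about three comparable masses or about more than three bodies.
\end{rem}

As in \cite{HOY}, the \textbf{Morse index} $m^-(q)$ of a collision-free solution on $\rr$ is the supremum, over compact intervals $I$, of the index of the second variation of the action on $H^1_0(I,\X)$. Set
\begin{equation}\label{eq:eps}
\ep^2=\frac{m_3(m_1+m_2)^2}{m_1m_2(m_1+m_2+m_3)}.
\end{equation}

\begin{thm}\label{thm:index}
Under the assumptions of Theorem \ref{thm:scatter}, for every $a\in\Eh$ and almost every $b\in\Eh$ the following holds. For each integer $k$ of a certain parity, depending on $(a,b)$, with
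\begin{equation}\label{eq:k}
1.65\,\pi\le \ep k\le 1.7\,\pi,
\end{equation}
there is a collision-free solution $q$ of energy $h$ which scatters $a$ to $b$ and has
$$m^-(q)=(d-2)k.$$
In particular there are at least $c\,m_3^{-1/2}$ distinct such orbits, with $c=c(m_1,m_2)>0$.
\end{thm}

\begin{proof}
Combine Propositions \ref{prop:solution} and \ref{prop:null}.
\end{proof}

In our solutions the light body turns sharply around the two heavy ones alternately, $k$ times in all. This transfers energy of order one, as in Galperin's billiard \cite{Gal}. Chains of near-collisions have been studied as degenerate billiards in \cite{Bol,FKM}. The lower bound in \eqref{eq:k} forces the normalized configuration to travel farther than $\pi$, which prevents escape to infinity. This is the coercivity condition of Lie and Yu \cite{LY}. The upper bound makes the motion cheaper than a total collision.

For $d\ge3$ the collision-free configurations form a simply connected space, so no homotopy class enforces the turns. Moreover each turn carries $d-2$ negative directions, as in Tanaka's estimate for collisions \cite{Tan}. We therefore minimize under a natural constraint, in the spirit of Lyapunov--Schmidt reduction: on a short interval around each turn, the relative position of the close pair must solve its own equation of motion. Most of the work goes into showing that this constraint exerts no force, uniformly in $a$ and $b$.

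Section \ref{sec:action} contains estimates of the action. The constrained minimizers are constructed in Section \ref{sec:min} and analysed near each turn in Section \ref{sec:local}. Section \ref{sec:index} computes their Morse indices and shows that collisions are exceptional.

\textbf{Notations}.
\begin{itemize}
\item Unless stated otherwise, $c,C>0$ depend only on $m_1,m_2,d$, and $\ep$ is small in terms of these.
\item $\angle(u,u')\in[0,\pi]$ is the angle between two non-zero vectors.
\item The \emph{angular length} of a curve $\gamma$ avoiding the origin is the length of $\gamma/|\gamma|$.
\end{itemize}

\section{Estimates of the action functional}\label{sec:action}

\subsection{Coordinates and known results.}
After a change of the time unit, $m_1+m_2=1$. Put
$$x=q_2-q_1,\quad y=q_3-m_1q_1-m_2q_2,\quad Y=\ep y,\quad g_i=q_3-q_i,$$
so that $g_1=y+m_2x$ and $g_2=y-m_1x$. We identify $q$ with $(x,Y)\in\rr^{2d}$. The Lagrangian divided by $m_1m_2$ is $\ey|\dot q|^2+V$, where $|\cdot|$ is the Euclidean norm and
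$$V=\frac1{|x|}+\ep^2(1+m_3)\Big(\frac{m_1}{|g_1|}+\frac{m_2}{|g_2|}\Big).$$
By scaling it suffices to treat the energy level $\ey|\dot q|^2-V=\ey$. From now on $a=(a_x,a_Y)$ and $b$ are collision-free unit vectors.

Near body $i\in\{1,2\}$ we use other Jacobi coordinates. Let $j=3-i$, $M=m_i+m_3$, $\nu=m_3/M$, $g=g_i$ and $\xi=q_j-q_i-\nu g$. The Lagrangian is then the sum of a Kepler Lagrangian in $\xi$ and a positive multiple of
\begin{equation}\label{eq:gLag}
\ey|\dot g|^2+\frac M{|g|}+W,\qquad
W=\frac{m_j}{\nu(1-\nu)}\Big(\frac{1-\nu}{|\xi+\nu g|}+\frac{\nu}{|\xi-(1-\nu)g|}-\frac1{|\xi|}\Big).
\end{equation}
Taylor's formula gives $|\partial_g^lW|\le C|g|^{2-l}|\xi|^{-3}$ for $l=0,1,2$ and $|g|\le|\xi|/2$. The equation for $g$ is
\begin{equation}\label{eq:g}
\ddot g=-Mg/|g|^3+\nabla_gW(g,\xi(t)).
\end{equation}

We use three known results.
\begin{enumerate}
\item[(F1)] For two or three bodies, a minimizer of the action with fixed ends and fixed time has no collision at interior times \cite{Mar,Che,FT}.
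\item[(F2)] In a positive energy level, the states that are hyperbolic in the future form an open set. On it the limit velocity is an analytic submersion into the sphere. The same holds for the past \cite[Theorem 3.1]{DMMY}.
\item[(F3)] At a binary collision $g=0$, the one-sided limits of $\xi$, $\dot\xi$ and $g/|g|$ exist. A solution is regularized by requiring these limits and the total energy to agree on the two sides. The energy level, completed by the collision states $(\xi,\dot\xi,g/|g|)$, is an analytic manifold. After a time change it carries an analytic local flow, nowhere tangent to the submanifold of collision states \cite{Sp,Mos}.
\end{enumerate}

\subsection{Free minimizers.}
For an $H^1$ path on an interval $I$ let
$$\A(q;I)=\int_I\ey|\dot q|^2+V(q)+\ey\,dt .$$
This is at least $|I|/2$ and at least the Euclidean length of the path. Let $D(p,p')$ be the infimum of $\A$ over paths from $p$ to $p'$ of any duration, and let $D(p)=D(p,0)$.

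\begin{lem}\label{lem:average}
Let $I$ have length $T$, let $c_1,c_2,c_3:I\to\rr^d$ be continuous, and let $0\le\beta_l\le C$. Any $z',z''\in\rr^d$ are joined by a path $z\in H^1(I)$, within distance $T^{2/3}$ of the affine path, with
$$\int_I\ey|\dot z|^2+\sum_l\frac{\beta_l}{|z-c_l|}\,dt\le\frac{|z''-z'|^2}{2T}+CT^{1/3}.$$
\end{lem}

\begin{proof}
Add $\operatorname{dist}(t,\partial I)^{2/3}\omega$ to the affine path, with $|\omega|\le1$. The kinetic term grows by at most $CT^{1/3}$. The mean of $|z-c_l|^{-1}$ over $\omega$ in the unit ball is at most $C\operatorname{dist}(t,\partial I)^{-2/3}$. Hence some $\omega$ works.
\end{proof}

Thus any path $x$ on $I$ can be completed by a path $Y$, with prescribed ends $Y',Y''$, so that
\begin{equation}\label{eq:complete}
\A(q;I)\le\int_I\ey|\dot x|^2+\frac1{|x|}+\ey\,dt+\frac{|Y''-Y'|^2}{2T}+C\ep^2T^{1/3}.
\end{equation}
Choose $x$ by Lemma \ref{lem:average} as well, and take $T=l$ or $T=l^{3/2}$, where $l=|p-p'|$. We obtain bounds of the kind used in \cite{MV20}, here uniform in $\ep$:
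\begin{equation}\label{eq:D}
D(p,p')\le l+Cl^{1/3},\qquad\text{and}\qquad D(p,p')\le Cl^{1/2}\ \text{ if } l\le1 .
\end{equation}

\begin{lem}\label{lem:straight}
Let $I$ be a compact interval or a half-line, and let $q$ minimize $\A$ with fixed ends on every compact subinterval. Let $z$ be one of $x,y,g_1,g_2$, and let $w$ be its mean velocity on $I$ (on a half-line, $w=\lim z(t)/t$). Then for $[t,t+s]\subset I$,
$$|z(t+s)-z(t)-sw|\le Cs^{2/3},\qquad \int_t^{t+s}\frac{dt}{|x|}\le Cs^{1/3}.$$
\end{lem}

\begin{proof}
On a subinterval $J$, vary $x$ alone or $y$ alone and compare with Lemma \ref{lem:average}. This gives the second inequality, and also $\int_J|\dot z-w_J|^2dt\le C|J|^{1/3}$, where $w_J$ is the mean velocity on $J$. So $|w_{J'}-w_J|\le C|J|^{-1/3}$ whenever $J'\subset J$ and $|J'|\ge|J|/2$. Now double $[t,t+s]$ repeatedly inside $I$ and sum the geometric series.
\end{proof}

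\subsection{Paths cheaper than a total collision.}
The \emph{defect} of a path $q$ from $p$ to $p'$ is
$$\df(q)=\A(q)-D(p)-D(p').$$
By the triangle inequality for $D$, the defect of a subpath is at most the defect of the whole path.

\begin{lem}\label{lem:defect}
Let $q$ run from $P$ to $Q$, where $|P|=|Q|\ge1$, and let $\df(q)\le-c_0<0$. Then $q$ avoids the origin. Suppose its angular length is at least $3\pi/2$, and translate time so that $|q|$ is smallest at $t=0$. Then, with constants depending also on $c_0$:
\begin{enumerate}
\item[(a).] $c\le|q(0)|\le C$.
\item[(b).] The action between two times $t,t'$ is at most $C(|q(t)|+|q(t')|)$. With $s=|t'-t|$,
$$|q(t')-q(t)|\le C\big(s+\sqrt{s|q(t)|}\big).$$
\item[(c).] The angular length of $q$ before a time $t\le0$, or after a time $t\ge0$, is at most $C|q(t)|^{-1/3}$.
\end{enumerate}
\end{lem}

\begin{proof}
A one-point subpath $p$ has defect $-2D(p)$, so $r_0:=|q(0)|\ge c$ by \eqref{eq:D}. Hence $D(p)\le C|p|$ along $q$, which gives the first statement of (b). The second follows because $|q(t')-q(t)|^2$ is at most $2s$ times the action.

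Write $|dq|^2=dr^2+r^2d\alpha^2$, and let $\max(1,r_0)\le\Lambda\le|P|$. For $\Lambda_l=2^l\Lambda\le|P|$ put $\Lambda_l'=\min(2\Lambda_l,|P|)$. Consider the piece of $q$ between its first visits to the radii $\Lambda'_l$ and $\Lambda_l$, and let $\alpha_l$ be its angular length. The subpath from the start of this piece to time $0$ has negative defect, so its length is at most $\Lambda_l'+r_0+C\Lambda_l^{1/3}$. The piece itself therefore has length at most $\Lambda_l'-\Lambda_l+\Gamma_l$, where $\Gamma_l=2r_0+C\Lambda_l^{1/3}$. On it,
$$|dq|\ge(1-\lambda^2)|dr|+\lambda\Lambda_l\,d\alpha\qquad(0<\lambda\le1),$$
whence $\alpha_l\le\lambda+\Gamma_l/(\lambda\Lambda_l)$. Take $\lambda=\min(1,\sqrt{\Gamma_l/\Lambda_l})$ and sum over $l$. The angular length before the first visit to radius $\Lambda$ is at most
\begin{equation}\label{eq:tail}
C\big(\sqrt{r_0/\Lambda}+\Lambda^{-1/3}\big),
\end{equation}
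and the same bound holds after the last visit.

Take $\Lambda=\min(Kr_0,|P|)$ with a large constant $K$. If $r_0$ is large, the part of $q$ between these two visits has angular length at least $5\pi/4$. As in \cite[Lemma 3.1]{LY}, we use
$$|dq|\ge r_0\,d\alpha+\sqrt{1-r_0^2/r^2}\,|dr|,\qquad\int_{r_0}^\Lambda\sqrt{1-r_0^2/r^2}\,dr\ge\Lambda-\frac\pi2r_0 .$$
So this part has length at least $2\Lambda+\pi r_0/4$. Its length is also at most $2\Lambda+C(Kr_0)^{1/3}$. Thus $r_0\le C$, proving (a).

By (b) and \eqref{eq:tail}, the total angular length is bounded. By (b) again, a time $t\le0$ with $|q(t)|$ large precedes the first visit to radius $c|q(t)|$. The case $t\ge0$ is symmetric, so \eqref{eq:tail} gives (c).
\end{proof}

\subsection{Kepler arcs.}
For $E\ge0$ and a curve $\gamma$ in a Euclidean space, put
$$\LL_E(\gamma)=\int\sqrt{2E+2/|\gamma|}\,|d\gamma|,\qquad F_E(r)=\int_0^r\sqrt{2E+2/s}\,ds .$$
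Then $\int\ey|\dot\gamma|^2+|\gamma|^{-1}+E\,dt\ge\LL_E(\gamma)$, with equality exactly for the parametrization of energy $E$.

\begin{lem}\label{lem:kepler}
Let $E\ge0$.
\begin{enumerate}
\item[(a).] Suppose $\gamma$ starts at radius $r$, and either reaches the origin or has angular length at least $\pi$. Then $\LL_E(\gamma)\ge F_E(r)$, with equality only for the radial segment.
\item[(b).] Let $|p_-|=|p_+|>0$ and $\vartheta=\angle(p_-,p_+)<\pi$. Consider the curves from $p_-$ to $p_+$ that meet the origin, or whose normalization traverses a great circle arc of length in $(\pi,2\pi)$. Among them $\LL_E$ has a unique minimizer $\gamma^*$, up to parametrization. If $\vartheta=0$, it runs radially to the origin and back. If $\vartheta>0$, it is a Kepler arc of energy $E$, with true anomaly ranging over $[-\pi+\vartheta/2,\pi-\vartheta/2]$ and eccentricity $1\le e<1/\cos(\vartheta/2)$.
\item[(c).] Along a compact collision-free Kepler arc of energy $E$ in $\rr^d$ that sweeps an angle larger than $\pi$, the second variation with fixed ends and time is non-degenerate and has index $d-2$.
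\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha$ be the angular length parameter and $Z=|\gamma|^{1/2}e^{\sqrt{-1}\,\alpha/2}\in\mathbb C$. Then $\LL_E(\gamma)$ is the length of $Z$ in the Levi-Civita metric $8(1+E|Z|^2)|dZ|^2$. This metric is complete and rotationally symmetric, with curvature $\le0$. Its geodesics are the unique minimizers between their ends, and their squares are Kepler orbits of energy $E$. Projecting $Z$ to the real axis proves (a).

In (b), let $\gamma^*$ correspond to the geodesic along which $\alpha$ increases by $2\pi-\vartheta$. It is symmetric about its pericentre, which gives the stated description. If $\gamma$ meets the origin or has angular length at least $2\pi$, apply (a) from both ends. Otherwise, let $\psi$ be the length of its great circle arc. The ends of that arc are at spherical distance $2\pi-\psi<\pi$. By the triangle inequality, the angular length of $\gamma$ is at least $\psi+(2\pi-\psi-\vartheta)$. Equality forces $\gamma/|\gamma|$ to run monotonically along one great circle. The claim follows, since the distance between two points of a circle $|Z|=\mathrm{const}$ increases strictly with their angle up to $\pi$.

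In (c), the swept angle lies in $(\pi,2\pi)$. Each of the $d-2$ normal components of a Jacobi field solves $\ddot u=-u/|\gamma|^3$. The solutions are the linear coordinates of $\gamma$, whose zeros are an angle $\pi$ apart. So each normal direction contributes index one and no kernel. In the plane of motion, the second variation dominates that of $\LL_E$, which is positive except on tangential fields $f\dot\gamma$. On these it equals $\int\dot f^2|\dot\gamma|^2dt>0$.
\end{proof}

\section{A constrained minimization problem}\label{sec:min}

\subsection{Links.}
For $e\in[\ey,7]$, consider the orbit of $\ddot G=-G/|G|^3$ with pericentre distance $1$ and eccentricity $e$. Let $\tau(e)$ be the time from the pericentre to the true anomaly $0.52\pi$. It is finite because $7|\cos0.52\pi|<1$.

\begin{defi}\label{def:link}
A \textbf{link} of a path at body $i\in\{1,2\}$, with centre $t_0$ and size $\vr=|g(t_0)|$, is an interval
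$$|t-t_0|\le\tau(e)\vr^{3/2}M^{-1/2},\qquad e\in[\ey,7],$$
with the following properties. On it $\xi\ne0$ and
\begin{equation}\label{eq:size}
|g|\le\delta\min(|\xi|,|\xi|^{1/2}).
\end{equation}
If $\vr>0$, then $g$ solves \eqref{eq:g} on it, and at $t_0$ we have $\langle g,\dot g\rangle=0$ and $\vr|\dot g|^2=M(1+e)$.
\end{defi}

A link of size $0$ is a single instant of binary collision. No equation is imposed on $\xi$. Under \eqref{eq:size}, the last term of \eqref{eq:g} is $O(\delta^3)$ times the Kepler term. We fix $\delta\le10^{-4}$ so small that on a link of positive size, $\vr/2\le|g|\le C\vr$ and the two end values of $g$ make an angle larger than $0.95\pi$.

On a link at body $i$ we have $|g_i|\le2\delta|x|$, hence $|y|\le2|x|$ and $|q|\le2|x|$. The linear map $q\mapsto\ep g_1$ has norm $1+O(\ep^2)$. Applying it to $q/|q|$ shows:
\begin{equation}\label{eq:leg}
\text{between links at different bodies, the angular length is at least }(1-6\delta)\ep .
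\end{equation}

Given $a$ and $b$, choose $i^-\in\{1,2\}$ maximizing $|g_i(a)|$, and $i^+$ maximizing $|g_i(b)|$. Since $x=g_1-g_2$ and $y=m_1g_1+m_2g_2$, for $i=i^-$ we get
\begin{equation}\label{eq:anchor}
|g_i(a)|\ge\tfrac13,\qquad \angle\big(g_i(a),\,g_i(a)-g_j(a)\big)\le\pi/2,
\end{equation}
and likewise for $b$ and $i^+$. Let $k$ satisfy \eqref{eq:k}, with $k$ odd if and only if $i^-=i^+$. A path is \textbf{admissible} if it has $k$ marked disjoint links, alternately at the two bodies, beginning at $i^-$. The complementary intervals are its \textbf{free arcs}, on which nothing is required. By \eqref{eq:leg}, an admissible path avoiding the origin has angular length larger than $3\pi/2$.

\subsection{Existence of minimizers.}

\begin{prop}\label{prop:test}
There is $c_0=c_0(m_1,m_2,d)>0$ such that, for small $\ep$, any $P,Q$ with $|P|,|Q|\ge1$ are joined by an admissible path of defect at most $-c_0$.
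\end{prop}

\begin{proof}
Let $\sigma>0$ be small. By the direct method some path realizes $D(P)$. Its duration $T$ is at least $c|P|$, because $|P|^2/2T\le D(P)$. Follow it backwards from the origin until $|x|=\sigma$ for the first time, say at $x=\sigma n_-$ after a time $s$. Lemma \ref{lem:straight} gives $s/\sigma\le Cs^{1/3}$. So this point exists, $s\le C\sigma^{3/2}$, and there $|Y|\le C\sigma^{3/2}+C\ep$.

Delete the piece between this point and the origin. Its action is at least $F_0(\sigma)=2\sqrt{2\sigma}$. By \eqref{eq:D}, we can continue instead to the configuration with $x=\sigma n_-$ and $g_{i^-}=0$, at a cost $C\sigma^{3/4}+C\sqrt\ep$. Do the same for $Q$ and $i^+$, obtaining a unit vector $n_+$.

Put $\theta=\angle(n_-,n_+)$, $\kappa=\ep(k-1)$ and $\Theta=\sqrt{\theta^2+\kappa^2}$. Then $1.6\pi\le\Theta\le1.98\pi$. Let $(r(t),\varphi(t))$ be the parabolic Kepler arc, in polar coordinates, from $(\sigma,0)$ to $(\sigma,\Theta)$. It is a chord in the $Z$-plane, with Kepler action $4\sqrt{2\sigma}\sin(\Theta/4)$ and duration at most $C\sigma^{3/2}$. Set
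$$x(t)=r(t)\,n(\theta\varphi(t)/\Theta),$$
where $n(\cdot)$ is a shortest unit-speed arc from $n_-$ to $n_+$.

Let body $3$ collide alternately with the two heavy bodies at the $k$ times $t_m$ given by $\kappa\varphi(t_m)/\Theta=\ep(m-1)$. Use \eqref{eq:complete} between these times. Since $|y(t_{m+1})-y(t_m)|=r(t_m)(1+O(\ep))$, the last two terms of \eqref{eq:complete} add up to
$$\int\ey r^2(\kappa\dot\varphi/\Theta)^2\,dt+o(1)\qquad(\ep\to0),$$
uniformly in the data. The resulting path is admissible, and its defect is at most
$$-4\sqrt{2\sigma}\,(1-\sin0.495\pi)+C\sigma^{3/4}+o(1).$$
Fix $\sigma$ small, and then take $\ep$ small.
\end{proof}

\begin{prop}\label{prop:min}
For small $\ep$ and all $a,b,k$ as above, there is an admissible path $q:\rr\to\rr^{2d}$ with the following properties.
\begin{enumerate}
\item[(a).] It is \emph{minimal}: if a compact piece is replaced by a path with the same ends and any duration, and the result is admissible, then the action is not lowered.
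\item[(b).] All compact subpaths have defect at most $-c_0$, and (a)--(c) of Lemma \ref{lem:defect} hold.
\item[(c).] On the open free arcs, $q$ is a collision-free solution of energy $\ey$. Moreover $\dot q(-\infty)=a$ and $\dot q(+\infty)=b$.
\end{enumerate}
\end{prop}

\begin{proof}
For $R\ge1$, minimize $\A$ over admissible paths from $-Ra$ to $Rb$. By Proposition \ref{prop:test} and Lemma \ref{lem:defect}, a minimizing sequence stays away from the origin and has bounded durations and $H^1$ norms. Pass to a uniformly convergent subsequence along which the centres, sizes and parameters $e$ of the links converge. If a limiting size is positive, then $g$ converges in $C^1$ on that link, by \eqref{eq:g}. If it is zero, the link shrinks to a binary collision. The links remain disjoint by \eqref{eq:leg}. So the limit $q_R$ is admissible, and it is a minimizer by lower semicontinuity.

Apply Lemma \ref{lem:defect} to $q_R$. By \eqref{eq:anchor}, the first link is at angular distance at least $c\ep$ from $-a$, and the last link is at least that far from $b$. Hence all links lie in a time interval that is bounded independently of $R$. As $R\to\infty$, the domains exhaust $\rr$, and a subsequence converges in the same way to an admissible $q$ satisfying (b). A competitor for $q$ can be spliced into $q_R$ at a cost $o(1)$, by \eqref{eq:D}. This proves (a).

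The free arcs are unconstrained minimizers with free time, so (F1) gives the first part of (c). For large $|t|$ we have $|q(t)|\ge c|t|$, and $q/|q|$ tends to $-a$ or $b$. As these are collision-free, $\ddot q=O(t^{-2})$. Thus $\dot q$ converges to unit vectors, which must be $a$ and $b$.
\end{proof}

Let $t_1<\dots<t_k$ be the centres of the links of $q$. From \eqref{eq:leg} and Lemma \ref{lem:defect}(c),
\begin{equation}\label{eq:count}
\ep(m-1)\le C|q(t_m)|^{-1/3}\ \text{ if }t_m\le0,\qquad
\ep(k-m)\le C|q(t_m)|^{-1/3}\ \text{ if }t_m\ge0 .
\end{equation}

\section{Dynamics of a minimizer near its links}\label{sec:local}

\begin{defi}
A link of size $0$ is \textbf{regular} if $q$ is a regularized solution near it. A link of positive size is \textbf{regular} if $\ey<e<7$ and the link lies in the interior of a compact interval $I$ such that:
\begin{itemize}
\item on $I$, \eqref{eq:size} holds strictly and $g$ solves \eqref{eq:g};
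\item the second variation with respect to $g$ on $H^1_0(I)$ is non-degenerate of index $d-2$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop:regular}
For small $\ep$, all links of all the paths in Proposition \ref{prop:min} are regular.
\end{prop}

For the proof, consider a sequence $\ep_n\to0$ with arbitrary data $a,b,k$, the corresponding paths $q$, and one link of each, with centre $t_m$ and size $\vr$. It suffices to show that these links are regular along a subsequence. We mostly omit the index $n$ and pass to subsequences freely. In this section, constants may depend on the sequence.

Put $r=|x(t_m)|\ge c$. Call the link \emph{near} if $r$ is bounded, and \emph{far} if $r\to\infty$. Let $w_-$ and $w_+$ be the mean velocities of $g$ on the preceding and the following free arc, and let $v=\max|w_\pm|$.

\subsection{The speed of the light body.}

\begin{lem}\label{lem:short}
The duration of a near link tends to $0$. So does the duration of each bounded free arc adjacent to it.
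\end{lem}

\begin{proof}
We change $y$ only. First we remove two links. By \eqref{eq:count} and Lemma \ref{lem:defect}(b), the middle third of the links lies in a bounded region and in a time interval of bounded length. So it contains four consecutive links, other than the given link and its neighbours, whose centres lie within a time $C\ep$. Let $I$ be the interval between the first and the fourth. On $I$ the vector $x$ is constant up to $o(1)$, with norm $r'\ge c$ say. The path $y|_I$ has length at least $5r'/2$, while its ends are at most $3r'/2$ apart. Replacing it by the path of Lemma \ref{lem:average} removes two links and lowers the action by at least
$$\ep^2\big(2r'^2/|I|-C|I|^{1/3}\big)\ge c\ep .$$

Suppose now that the given link, or a bounded adjacent arc, lasts at least $\tau_0>0$. In the first case let $I'$ be the link. In the second, let $I'$ be the part of the arc of length $\tau_0$ next to the link. Then $|I'|$ is bounded above and below, and $x$ is bounded on $I'$. Also $y$ is bounded at the ends of $I'$. In the second case this follows from Lemma \ref{lem:straight}: if the arc lasts $T$, then $|y|\le2|x|\le C(1+T)$ at both its ends, so the mean velocity of $y$ is bounded.

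Place collisions at equally spaced times in $I'$, either three in place of the link or two new ones on the arc, and join them by Lemma \ref{lem:average}. This costs $O(\ep^2)$. The two changes together give an admissible path of smaller action, a contradiction.
\end{proof}

\begin{lem}\label{lem:speed}
We have $v\ge c$, $v^2\sqrt r\to\infty$ and $\vr\le Cv^{-2}$. Moreover there is $\eta>0$ such that both adjacent arcs last at least $\eta r/v$, and such that $|\xi|\ge r/2$ and $|g|\le 2\eta r$ within that time from the link.
\end{lem}

\begin{proof}
For a near link, Lemma \ref{lem:short} gives $\vr\to0$. It also gives $v\to\infty$, since $g$ changes by at least $r/2$ on a bounded adjacent arc. For a far link, \eqref{eq:size} gives $\vr\le C\sqrt r$, so the link lasts at most $Cr^{3/4}$. In both cases $\vr=o(r)$, and $x=x(t_m)+o(r)$ on the link.

Let the link be far, with $t_m<0$, the other case being symmetric. If $m=1$, then $|w_-|=|g_i(a)|\ge1/3$. Otherwise, let $r'$ be the value of $|x|$ at the start of the preceding arc. There $|g|\ge r'/2$. Lemma \ref{lem:defect}(b), applied between that time and $0$, shows that $r\le Cr'$ and that the arc lasts at most $Cr'$. Hence $|w_-|\ge c$. This proves the first two claims.

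Suppose an adjacent arc lasts less than a small multiple of $r$. Then $x$ changes little on it, $g$ changes by at least $r/2$, and so the arc lasts at least $r/2v$. Together with Lemmas \ref{lem:straight} and \ref{lem:defect}(b), this gives the last claim for all small $\eta$. We take $\eta$ so small that $|W|\le M/(2|g|)$ whenever $|\xi|\ge r/2$ and $|g|\le3\eta r$.

Finally, suppose $\vr v^2\to\infty$, with $v=|w_-|$ say. Let the link start at $t_-$, and let $s$ be the smaller of its duration and $\eta r/v$. Then $\vr=o(vs)$ and $s^{2/3}=o(vs)$. By Lemma \ref{lem:straight}, the integral of \eqref{eq:gLag} over $[t_--s,t_-+s]$ is at least $(\ey-o(1))v^2s$. Keep $\xi$, and replace $g$ on this interval by two paths from Lemma \ref{lem:average} that meet in a collision at $t_-+s/2$. The integral becomes at most
$$\frac{(1+o(1))v^2s^2}{3s}+\frac{C\vr^2}{s}+Cs^{1/3}=\big(\tfrac13+o(1)\big)v^2s .$$
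The collision serves as the new link, so this contradicts minimality.
\end{proof}

\subsection{The angle of a turn.}
We must exclude that the light body passes almost straight by a heavy one. The first and the last link are the delicate ones.

\begin{lem}\label{lem:first}
If $m=1$, then $\angle(x(t_1),-a_x)\le0.37\pi$ for large $n$. The analogous statement holds for $m=k$ and $b_x$.
\end{lem}

\begin{proof}
If the link is far, then $t_1<0$ by \eqref{eq:count}. The angle then tends to $0$, by Lemma \ref{lem:defect}(c) and $|Y|\le2\ep|x|$. So let the link be near, and suppose the angle exceeds $0.37\pi$ along a subsequence. In this proof we translate time so that the first free arc is $(-\infty,0]$, and we assume $a\to\bar a$.

\emph{Step 1: the limit.} On $(-\infty,0]$, $x$ converges locally uniformly to a path $\bar x$, and $Y(t)\to t\bar a_Y$ by Lemma \ref{lem:straight}. By \eqref{eq:complete}, $\bar x$ minimizes the Kepler action on compact intervals. By (F1) it is a collision-free Kepler orbit. Lemma \ref{lem:straight} shows that it is not periodic and that its energy is $E=\ey|\bar a_x|^2$. Note that $\ey-E=\ey|\bar a_Y|^2$.

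\emph{Step 2: the direction at infinity.} We claim that for large $s$ and $n$,
\begin{equation}\label{eq:dir}
\angle(x(-s),-a_x)\le Cs^{-1/4}.
\end{equation}
If $\bar a_x\ne0$, this follows from Lemma \ref{lem:straight}. Let $\bar a_x=0$, and put $\rho(s)=|x(-s)|$. For $s\ge1$ the same lemma gives $\rho\le Cs$ and $|y(-s)|\ge cs/\ep$. Hence
$$\ddot x=-x/|x|^3+f,\qquad|f|\le C\ep^2|x|/|y|^3\le C\ep^5s^{-2}.$$
Lemma \ref{lem:defect}(b) bounds the length of $x$ on $[-2s,-s]$ by $Cs$. So the Kepler energy of $x$ at time $-s$ is within $C\ep^5/s$ of $\ey|a_x|^2$. The Lagrange--Jacobi identity then gives
$$(\rho\rho')'\ge\frac1\rho-\frac{C\ep^5}s\ge\frac1{2\rho}.$$
Since $x\to\bar x$ in $C^1_{\rm loc}$ for $s\ge1$, there is a fixed $s_0$ at which $\rho,\rho'\ge c$. For $s\ge s_0$ we get $(\rho^2\rho'^2)'\ge\rho'$, and thus $\rho\ge cs^{2/3}$. Also $|x\wedge\dot x|\le C(1+\log s)$. Therefore $x/|x|$ travels at most $Cs^{-1/3}\log s$ before time $-s$. It tends to $-a_x/|a_x|$, so \eqref{eq:dir} follows.

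\emph{Step 3: the defect.} Fix $S$ large, so that $\angle(x(-S),x(0))\ge0.365\pi$. Let $t'=t_{m'}$, where $k-m'$ is the integer part of $0.005\pi/\ep$. By \eqref{eq:count}, $q(t')$ is bounded. By \eqref{eq:leg}, the angular length of $q$ on $[0,t']$ is at least $1.64\pi$.

Let $\gamma=(x,Y(0))$ on $[-S,0]$ and $\gamma=q$ on $[0,t']$. As $Y(0)\to0$, the angular length of $\gamma$ exceeds $2\pi$. Choose $t_*\in(0,t')$ so that both $\gamma|_{[-S,t_*]}$ and $\gamma|_{[t_*,t']}$ have angular length at least $\pi$. Since $V\ge1/|\gamma|$, Lemma \ref{lem:kepler}(a) gives
\begin{align*}
\A(q;[-S,t_*])&\ge F_E(|x(-S)|)+\int_{-S}^0\ey|\dot Y|^2+\ey|\bar a_Y|^2dt\\
&\ge F_E(|x(-S)|)+|\bar a_Y|^2S-o(1),\\
\A(q;[t_*,t'])&\ge F_{1/2}(|x(t')|).
\end{align*}

To bound $D$ from above, use \eqref{eq:complete} with a radial collision orbit for $x$. With energy $\ey$ this gives $D(q(t'))\le F_{1/2}(|x(t')|)+o(1)$. With energy $E$ it gives
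$$D(q(-S))\le F_E(|x(-S)|)+|\bar a_Y|^2\Big(S+\frac{(T-S)^2}{2T}\Big)+o(1),\qquad
T=\int_0^{|\bar x(-S)|}\frac{ds}{\sqrt{2E+2/s}}.$$
Along the Kepler orbit $\bar x$ we have $dT/dS=1+O(1/|\bar x|)=1+O(S^{-2/3})$, so $T-S=O(S^{1/3})$. Hence $q|_{[-S,t']}$ has defect at least $-CS^{-1/3}-o(1)$. For large $S$ this contradicts Proposition \ref{prop:min}(b).
\end{proof}

\begin{lem}\label{lem:angle}
For large $n$, $\angle(-w_-,w_+)\le0.88\pi$.
\end{lem}

\begin{proof}
Consider a bounded adjacent arc. At its other end, $g=(q_j-q_i)+g_j$ with $|g_j|\le2\delta|x|$. At the given link, $|g|\le C\vr\le Cv^{-2}$.

If the link is near, then $\vr\to0$, and $x$ changes by $o(1)$ along the arc. If it is far, then $\vr\le C$, and the neighbouring link is also far, by Lemma \ref{lem:short}. By \eqref{eq:count}, the two centres are on the same side of $t=0$. By Lemma \ref{lem:defect}(c), the directions of $x$ at the two ends of the arc differ by $o(1)$.

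In both cases the corresponding vector, $-w_-$ or $w_+$, makes an angle at most $3\delta+o(1)$ with $(q_j-q_i)(t_m)$. This settles $1<m<k$. If $m=1$, then $w_-=g_i(a)$. By \eqref{eq:anchor} and Lemma \ref{lem:first}, the angle is at most $0.5\pi+0.37\pi+3\delta+o(1)$. The case $m=k$ is symmetric.
\end{proof}

\subsection{Blow-up.}
Take positive numbers $\lambda=\lambda_n$ with $c\vr^{3/2}\le\lambda\le Cv^{-3}$, and set
$$G_n(t)=(M\lambda^2)^{-1/3}g(t_m+\lambda t),\qquad\omega_\pm=\lim(\lambda/M)^{1/3}w_\pm .$$
A \emph{Kepler link} is a link for the equation $\ddot G=-G/|G|^3$, without condition \eqref{eq:size}.

\begin{lem}\label{lem:blowup}
A subsequence of $G_n$ converges locally uniformly on $\rr$ to a path $G$. It consists of a Kepler link centred at $0$ and two Kepler half-orbits, both of energy $E=\ey|\omega_-|^2=\ey|\omega_+|^2$. Suppose the limits of $G/|G|$ at $\pm\infty$ make an angle at most $0.9\pi$. Then either $G$ is a collision-free Kepler orbit with $1\le e<7$, or $G$ moves on a single ray.
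\end{lem}

\begin{proof}
By Lemmas \ref{lem:straight} and \ref{lem:speed}, on intervals exhausting $\rr$,
$$|G_n(t)-t\omega_\pm|\le C(1+|t|^{2/3})+o(|t|)\qquad(\pm t\ge0).$$
With $\xi$ kept fixed, $G_n$ minimizes
$$J_n=\int\ey|\dot G|^2+\frac1{|G|}+W_n(G,t)\,dt$$
on compact intervals, among paths with a link. Here $W_n\to0$ locally uniformly together with two $G$-derivatives, because $\lambda^2/r^3\to0$. Condition \eqref{eq:size} holds strictly on bounded sets, because $\lambda^{2/3}=o(\sqrt r)$.

Comparison with collision paths bounds $G_n$ in $H^1_{\rm loc}$, so a subsequence converges. A Kepler link is a $C^1$ limit of links for $J_n$ with the same data at the centre. Hence the limit $G$ minimizes the Kepler action $J$ on large compact intervals, among paths with a Kepler link. By (F1), its two outer arcs are collision-free Kepler half-orbits. They are not periodic, since by Lemma \ref{lem:average} a minimizer with bounded ends has action $O(T^{1/3})$ in time $T$. So their energies are $E_\pm=\ey|\omega_\pm|^2$.

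Shorten a long piece of one half-orbit by a time $\Delta$, using a linear reparametrization. This changes $J$ by $E_\pm\Delta+o(1)$ as the length of the piece tends to infinity. Shortening one side and lengthening the other gives $E_-=E_+=E$. The same device shows that $G$ minimizes $J+E\cdot(\text{duration})$ between any two points on opposite half-orbits, among paths with a Kepler link and arbitrary duration.

Choose two such points with the same large norm. Their angle $\vartheta$ is at most $0.9\pi+o(1)$, so $1/\cos(\vartheta/2)<7$ and $\pi-\vartheta/2>0.52\pi$. Thus the curve $\gamma^*$ of Lemma \ref{lem:kepler}(b) contains a Kepler link. Since $G$ contains one too, it belongs to the class of curves in that lemma. Hence $G=\gamma^*$ between the two points.
\end{proof}

\begin{lem}\label{lem:collision}
Let a path have a link of size $0$, near which it is minimal among paths with one link at the same body. If the one-sided limits of $g/|g|$ make an angle at most $0.9\pi$, then the path is a regularized solution near the link.
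\end{lem}

\begin{proof}
Apply the proof of Lemma \ref{lem:blowup} to this one path, with $\lambda\to0$. The limit has a collision, so the two directions agree. Variations of $\xi$ with $g$ fixed preserve the link, so $\xi$ solves its equation and is $C^1$. The energy is $\ey$ on both sides. Now use (F3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Lemma \ref{lem:blowup} with $\lambda=v^{-3}$ gives $|w_\pm|=(1+o(1))v$. Put
$$\vartheta(s)=\angle(g(t_m-s),g(t_m+s)).$$
By Lemmas \ref{lem:straight} and \ref{lem:angle}, there is $K$ such that $\vartheta(s)<0.9\pi$ for $Kv^{-3}\le s\le\eta r/v$. Let $\lambda$ be the largest $s\in(0,Kv^{-3}]$ with $\vartheta(s)\ge0.9\pi$. If there is no such $s$, then $\vr=0$, and the link is regular by Lemma \ref{lem:collision}.

Otherwise $\lambda$ is at least half the duration of the link, and Lemma \ref{lem:blowup} applies. The angle $\angle(G(-s),G(s))$ equals $0.9\pi$ at $s=1$ and is at most $0.9\pi$ for $s\ge1$. So $G$ is a collision-free Kepler orbit with $1\le e<7$. Let $I_0$ be its link, and $I_1$ a compact interval containing $I_0$ in its interior.

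Let $Q$ be the second variation of $J$ at $G$. By Lemma \ref{lem:kepler}(c), it is non-degenerate of index $d-2$ on both $H^1_0(I_0)$ and $H^1_0(I_1)$. Consequently,
\begin{equation}\label{eq:schur}
Q\text{ is positive definite on the $Q$-orthogonal complement of $H^1_0(I_0)$ in $H^1_0(I_1)$.}
\end{equation}
The implicit function theorem gives critical points $G_n^*$ of $J_n$ on $I_1$, with the same ends as $G_n$, converging to $G$ in $C^2$. The pericentre of $G$ is non-degenerate and $\ey<e<7$. So $G_n^*$ contains a link, and $J_n(G_n)\le J_n(G_n^*)$.

Suppose $u_n=G_n-G_n^*\ne0$ on $I_1$ for infinitely many $n$. As $u_n\to0$ uniformly, Taylor's formula gives $Q(u_n)\le o(\|u_n\|_{L^2}^2)$. A weak limit $u$ of $u_n/\|u_n\|_{H^1}$ is then non-zero and satisfies $Q(u)\le0$. Both $G_n$ and $G_n^*$ solve the Euler--Lagrange equation of $J_n$ on the link of $G_n$. Hence $u$ solves the Jacobi equation on $I_0$, so it is $Q$-orthogonal to $H^1_0(I_0)$. This contradicts \eqref{eq:schur}.

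Thus $G_n=G_n^*$ on $I_1$ for large $n$, and the link is regular.
\end{proof}

\section{The Morse indices of the scattering solutions}\label{sec:index}

From now on $\ep$ is fixed, and small enough for the previous sections to apply. This determines $\bar m$.

\begin{prop}\label{prop:solution}
The path $q$ of Proposition \ref{prop:min} is a regularized solution which scatters $a$ to $b$. Its collisions are its links of size $0$. If there are none, then $m^-(q)=(d-2)k$.
\end{prop}

\begin{proof}
Consider a link of positive size, and let $I$ be the interval in the definition of regularity. Perturb $\xi|_I$ in $H^1$, and perturb the end values of $g|_I$. By non-degeneracy, \eqref{eq:g} has a unique nearby solution with the new data, and it depends smoothly on them. This solution still contains a link, since the pericentre is non-degenerate and all inequalities are strict.

Apply this to variations of $\xi$ supported in $I$. As $g$ is already critical, minimality gives the equation for $\xi$ on $I$. The interval $I$ overlaps both adjacent free arcs, so $q$ solves \eqref{eq:newton} across the link. Links of size $0$ are regularized collisions, by Proposition \ref{prop:regular}.

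Now let all sizes be positive. The $k$ intervals $I$ are disjoint. Let $\mathcal N$ be the space of variations of $g$ alone, supported in these intervals. On $\mathcal N$, the form $d^2\A$ is non-degenerate of index $(d-2)k$. A compactly supported variation that is $d^2\A$-orthogonal to $\mathcal N$ solves the linearization of \eqref{eq:g} on each $I$. By the first paragraph, it is tangent to a smooth curve of admissible paths. Since $q$ is critical and minimal, $d^2\A\ge0$ on such variations. So the index is $(d-2)k$ on every sufficiently large compact interval.
\end{proof}

It remains to discard the collisions. We use the fact from weak KAM theory that curves calibrating a common function cannot cross; compare \cite{MV20}.

\begin{prop}\label{prop:null}
Fix $a$. The paths in Proposition \ref{prop:min} can be chosen so that, for almost every $b$ and all the corresponding $k$, they have no link of size $0$.
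\end{prop}

\begin{proof}
Let $D_m(P,p)$ be the infimum of $\A$ over paths from $P$ to $p$ with $m$ alternating links, beginning at $i^-$. The functions $D_m(-Ra,\cdot)-D(-Ra)$ lie between $-D(\cdot)$ and $D_m(0,\cdot)$, and they are equicontinuous by \eqref{eq:D}. Fix a sequence $R\to\infty$ along which they converge locally uniformly to functions $u_m$, for all $m\ge0$. For each $b$ and $k$, construct $q$ along a subsequence of this sequence.

Let $\gamma$ be a path from $p$ to $p'$ with one link, at the body where the $m$-th link belongs. Then
\begin{equation}\label{eq:calib}
u_m(p')-u_{m-1}(p)\le\A(\gamma).
\end{equation}
Equality holds for short pieces of $q$ around its $m$-th link. Indeed, the corresponding equality holds for $q_R$, and $\A$ is lower semicontinuous.

Let $\mathcal C$ be the manifold of collision states whose regularized orbit is hyperbolic at both ends and has finitely many collisions. By (F2) and (F3), the limit velocities $A^\pm$ are analytic on $\mathcal C$. For $m,l\ge1$, let $\mathcal Z_{m,l}\subset\{A^-=a\}$ consist of the states whose orbit on $[-1/l,1/l]$ has only this collision, at the body of the $m$-th link, and gives equality in \eqref{eq:calib}. This is a Borel set. It suffices to show that $A^+(\mathcal Z_{m,l})$ is a null set.

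Suppose two states in $\mathcal Z_{m,l}$ have the same $\xi$, and their directions $g/|g|$ are at most $0.9\pi$ apart. Exchange the outgoing halves of the two orbits. The sum of the actions is unchanged, so both new paths give equality in \eqref{eq:calib} and are minimal. By Lemma \ref{lem:collision}, the two states coincide. Thus the map $\xi:\mathcal Z_{m,l}\to\rr^d$ has finite fibres.

The analytic set $\{A^-=a\}\subset\mathcal C$ is a countable union of connected analytic manifolds. By (F2), the beam of $a$ has dimension $2d$ in the energy level. It is invariant under the flow, which is nowhere tangent to $\mathcal C$. So these manifolds have dimension at most $2d-1$. Those of smaller dimension have null image under $A^+$.

On a manifold of dimension $2d-1>d$, the analytic map $\xi$ has constant rank outside a closed null set. There it is locally a projection with fibres of positive dimension. By Fubini's theorem, $\mathcal Z_{m,l}$ is null in this manifold. Its image under $A^+$ is therefore null in the sphere of dimension $2d-1$.
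\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scatter}(b)]
By (F2), the collision-free bi-hyperbolic orbits with incoming velocity $a$ form a manifold of dimension $2d-1$, on which $A^+$ is smooth. By Propositions \ref{prop:solution} and \ref{prop:null}, the image of $A^+$ has full measure. By Sard's theorem, almost every point of the image is a regular value, and hence an interior point.
\end{proof}

\end{document}
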